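\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[british]{babel}
\usepackage[a4paper, margin=2.5cm]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{microtype}
\usepackage{hyperref}

\newcommand{\cP}{\mathcal P}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
\DeclareMathOperator{\rt}{rt}
\DeclareMathOperator{\diam}{diam}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\setlist{itemsep=0.1em, topsep=0.2em, parsep=0.1em}

\title{Routing permutations via matchings on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pebble sits on every vertex of a connected graph $G$ with $n$ vertices, and in one round we may exchange the pebbles along the edges of a matching. The routing number $\rt(G)$ is the number of rounds needed to realise the hardest permutation of the pebbles. We determine $\rt(G)$ for every $G$ up to an absolute constant factor, by showing that it has the same order as a multicommodity flow parameter. We deduce that $\rt(G) = O(\psi^{-1}\log n)$ if $G$ has vertex expansion $\psi$, which solves a problem of Nenadov, and that $\rt(G) = O(\log n/\log(d/\lambda))$ for every $(n,d,\lambda)$-graph with $\lambda < d$. A refinement of the latter bound is shown to be optimal throughout the range of the parameters.
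\end{abstract}

\section{Introduction}

Let $G$ be a connected graph with $n \ge 2$ vertices, with a pebble $p_v$ placed on each vertex $v$. In a \emph{round} we choose a matching in $G$ and, for each of its edges, exchange the two pebbles on the ends of that edge. For a permutation $\pi$ of $V(G)$, let $\rt(G,\pi)$ be the least number of rounds after which every $p_v$ can be on $\pi(v)$. The \emph{routing number} $\rt(G) = \max_\pi \rt(G,\pi)$ was first studied by Alon, Chung, and Graham \cite{acg}.

Much of the work on this parameter concerns expanders. An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices in which all adjacency eigenvalues but the largest have absolute value at most $\lambda$ (see \cite{hlw} for background). For such a graph with $\lambda < d$, Alon, Chung, and Graham proved
\begin{equation} \label{eq:acg}
    \rt(G) = O\left( \frac{d^2}{(d-\lambda)^2} \log^2 n \right)
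\end{equation}
and asked whether $O(\log n)$ rounds suffice for expanders of bounded degree. Horn and Purcilly \cite{hp} obtained constant bounds for certain dense expanders. Nenadov \cite{nenadov} showed that
\begin{equation} \label{eq:nenadov}
    \rt(G) = O\left( \frac{\log n}{\log (d/\lambda)} \right)
\end{equation}
provided that $d$ is sufficiently large and $\lambda < d/72$, which answers the question for strong expanders. Our first result removes both assumptions and sharpens the bound. For $0 < \lambda < d < n$, set
\[
    R(n,d,\lambda) = \min\left\{ n,\; 1 + \frac{\log(2 + n/m)}{\log(d/\lambda)} \right\},
    \qquad \text{where } m = \max\left\{ d, \frac{d}{d-\lambda} \right\}.
\]

\begin{theorem} \label{thm:spectral}
Every $(n,d,\lambda)$-graph $G$ with $\lambda < d$ satisfies $\rt(G) = O(R(n,d,\lambda))$.
\end{theorem}

In particular, \eqref{eq:nenadov} holds for all $\lambda < d$. As $\log(d/\lambda) \ge (d-\lambda)/d$, the right-hand side of \eqref{eq:acg} can be replaced by its square root. There is also a gain within the range of Nenadov's theorem: for $d = n/\log n$ and $\lambda = d/100$, say, we get $O(\log\log n)$ rounds in place of $O(\log n)$. The next result shows that $R$ is the right function. Its assumption on $\lambda$ is necessary up to the value of the constant, since $\lambda \ge \sqrt{d/2}$ in every $(n,d,\lambda)$-graph with $d \le n/2$.

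\begin{theorem} \label{thm:lower}
There is a constant $C$ such that, for all integers $n > d$ and all $\lambda$ with $C\sqrt d \le \lambda < d$, there exists an $(n', d', \lambda d'/d)$-graph $G$ with $n' = \Theta(n)$, $d' = \Theta(d)$ and $\rt(G) = \Omega(R(n,d,\lambda))$.
\end{theorem}

Regularity and eigenvalues are not needed for fast routing. Let $N(X)$ be the set of vertices outside $X$ with a neighbour in $X$, and let
\[
    \psi(G) = \min\left\{ |N(X)|/|X| \colon X \subseteq V(G),\ 1 \le |X| \le n/2 \right\}
\]
be the \emph{vertex expansion} of $G$. Note that $2/n \le \psi(G) \le 2$ for connected $G$.

\begin{theorem} \label{thm:expansion}
Every connected graph $G$ with $n$ vertices and $\psi(G) = \psi$ satisfies
\[
    \frac{1}{\psi} \le \rt(G) = O\left( \frac{\log(\psi n)}{\psi} \right).
\]
\end{theorem}

The lower bound is a standard observation (cf.\ \cite{acg,bapat}). A $d$-regular graph with Cheeger constant at least $\eps$ has $\psi \ge \eps/d$, so its routing number is $O((d/\eps)\log n)$. This solves the problem posed at the end of \cite{nenadov}, where the best known bound was $O((d/\eps)^4\log^2 n)$, and it answers the question of Alon, Chung, and Graham for all expanders.

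Both upper bounds come from a description of the routing number of an arbitrary graph. It uses a version of the flow number of Kolman and Scheideler \cite{ks} in which congestion is measured at vertices.

\begin{definition}
A \emph{uniform flow} in $G$ consists of a random $u$--$v$ path $P_{uv}$ for each ordered pair $(u,v) \in V(G)^2$. The \emph{load} of a vertex $x$ is $\frac1n \sum_{u,v} \Pr[x \in P_{uv}]$. The \emph{flow number} $F(G)$ is the least integer $T$ for which there is a uniform flow whose paths have at most $T$ vertices and whose loads are at most $T$.
\end{definition}

\begin{theorem} \label{thm:flow}
There is a constant $C$ such that every connected graph $G$ satisfies
\[
    F(G) - 1 \le \rt(G) \le C \cdot F(G).
\]
\end{theorem}

For example, suppose that $G$ is vertex-transitive and let $P_{uv}$ be a uniformly random shortest $u$--$v$ path. All vertices have the same load, and the average load is at most $\diam(G) + 1$. Since the diameter is a lower bound on $\rt(G)$, we obtain the following.

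\begin{corollary}
Every connected vertex-transitive graph $G$ satisfies $\rt(G) = \Theta(\diam(G))$.
\end{corollary}

The corresponding statement for packet routing, where packets may queue at a vertex, follows from the scheduling theorem of Leighton, Maggs, and Rao \cite{lmr} (see \cite{ks,st}). Courtney \cite{courtney} recently proposed to use that theorem, together with Valiant's random intermediate destinations \cite{valiant}, to get the bound $O(\frac{d}{d-\lambda}\log n)$ for clique expansions of Ramanujan hypergraphs. That argument treats the steps of a packet schedule as matchings, and the scheduling statement it uses is false for general permutations (see Section \ref{sec:remarks}). Passing from packets to pebbles is the main step of our proof.

Logarithms are natural, and all implicit constants are absolute. We make no attempt to optimise them.

\section{Rounding and scheduling paths} \label{sec:tools}

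This section contains two tools from the theory of packet routing. We need both of them with congestion at vertices, so we include the proofs. A family of paths may contain a path more than once, and each path has a fixed direction.

\begin{definition}
A family of paths is \emph{$T$-light} if each path has at most $T$ vertices and each vertex lies on at most $T$ of the paths.
\end{definition}

The first lemma is a form of the rounding theorem of Karp et al.\ \cite{karp}, proved by the method of Beck and Fiala \cite{bf}. Srinivasan and Teo \cite{st} used it for the same purpose as we do.

\begin{lemma} \label{lemma:rounding}
Let $P_1, \ldots, P_k$ be random paths in a graph, each with at most $T$ vertices. One can choose a possible outcome of each $P_j$ such that every vertex $x$ lies on at most $\sum_j \Pr[x \in P_j] + 2T$ of the chosen paths.
\end{lemma}
\begin{proof}
Give each pair $(j,P)$ the weight $\Pr[P_j = P]$, and call a pair \emph{floating} if its weight is in $(0,1)$. Suppose there are $f > 0$ floating pairs. The weights for each $j$ sum to $1$, so at most $f/2$ indices $j$ occur in floating pairs. Call a vertex \emph{crowded} if it lies on the paths of more than $2T$ floating pairs. There are fewer than $f/2$ crowded vertices. Hence some non-zero change of the floating weights preserves both the sum for each $j$ and the total weight through each crowded vertex. Move in this direction until a further weight becomes $0$ or $1$, and repeat until no pair is floating. The total weight through a vertex is constant while the vertex is crowded, and changes by at most $2T$ afterwards.
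\end{proof}

The second lemma is a variant of the theorem of Leighton, Maggs, and Rao \cite{lmr}. As in their proof, and in that of Rothvo\ss{} \cite{rothvoss}, we apply the Local Lemma on successively finer time scales. It is crucial for us that $s$ does not depend on the degrees of the graph.

\begin{lemma} \label{lemma:schedule}
There exists $s \in \mathbb N$ with the following property. For every $T$-light family $\cP$ there are integers $\tau(P,v) \in [0, sT]$, for $P \in \cP$ and $v \in P$, such that:
\begin{enumerate}[label=(S\arabic*)]
    \item \label{s:speed} if $v'$ is the vertex after $v$ on $P$, then $1 \le \tau(P,v') - \tau(P,v) \le 3$, and
    \item \label{s:load} for every vertex $v$ and every set $I$ of seven consecutive integers, at most $s$ paths $P$ satisfy $\tau(P,v) \in I$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{timetable} is a real function $t$ on the pairs $(P,v)$ with $v \in P \in \cP$. It is \emph{$(L,\rho)$-sparse} if, for every vertex $v$ and every real $y$, at most $\rho L$ paths satisfy $t(P,v) \in [y, y+L)$.

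\begin{claim} \label{claim:refine}
Let $L$ be a sufficiently large power of two, let $\rho \le 2$, and let $t$ be $(L,\rho)$-sparse. Then there is a timetable $\phi$ with values in $[0,L]$, which changes by at most $2/L$ between consecutive vertices of a path, such that $t + \phi$ is $(L/2, \rho + L^{-1/4})$-sparse.
\end{claim}

To prove the claim, take independent random variables $\xi_{P,b}$, for $P \in \cP$ and $b = 0,1,\ldots$, each uniform in $[0,2L]$. Write $\|x\|$ for the distance from $x$ to the nearest multiple of $2L$. For $P = v_0v_1\ldots$ and $i = (b + \theta)L^2$, where $b$ is an integer and $0 \le \theta < 1$, set
\[
    \phi(P,v_i) = \big\| (1-\theta)\xi_{P,b} + \xi_{P,b+1} + \theta\, \xi_{P,b+2} \big\|.
\]
The expression inside $\|\cdot\|$ is a continuous piecewise linear function of $i$ with slopes of absolute value at most $2L/L^2$. Thus $\phi$ changes by at most $2/L$ between consecutive vertices. By conditioning on all variables other than $\xi_{P,b+1}$, we see that $\phi(P,v_i)$ is uniform in $[0,L]$.

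For a vertex $v$ and an integer $a$, let $Z_{v,a}$ count the paths $P$ with $t(P,v) + \phi(P,v) \in J_a := [a, a + L/2 + 1)$. Then
\[
    \mathbb E Z_{v,a} = \frac1L \int_{J_a} \big| \{ P \colon y - L \le t(P,v) < y \} \big| \, dy \le \rho (L/2 + 1).
\]
Call $(P,v)$ \emph{relevant} to $(v,a)$ if $t(P,v) \in [a-L, a+L)$. There are at most $4L$ relevant pairs, only they can contribute to $Z_{v,a}$, and their contributions are independent. By Hoeffding's inequality, the event $\mathcal E_{v,a}$ that $Z_{v,a} > (\rho + L^{-1/4})L/2$ has probability at most
\[
    \exp\left( - \frac{2 (L^{3/4}/4)^2}{4L} \right) = \exp(-\sqrt L/32).
\]
We only consider the finitely many events which have a relevant pair. Each of them is determined by at most $12L$ of the variables $\xi_{P,b}$. Each variable affects at most $3L^2$ pairs $(P,v)$, and each pair is relevant to $2L$ events. Thus every event is mutually independent of all but at most $72L^4$ others. For large $L$, the Lov\'asz Local Lemma \cite[Corollary 5.1.2]{as} gives an outcome in which no $\mathcal E_{v,a}$ occurs. Every interval $[y, y+L/2)$ is contained in some $J_a$, so the claim follows.

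Let $L_*$ be a power of two such that Claim \ref{claim:refine} holds for all powers of two $L > L_*$, and such that the sums of $L^{-1/4}$ and of $2/L$ over these $L$ are at most $1$. Let $L_0$ be the least power of two with $L_0 \ge \max\{T, L_*\}$. The timetable $t(P,v_i) = 2i$ is $(L_0,1)$-sparse. Apply the claim successively with $L = L_0, L_0/2, \ldots, 2L_*$ (not at all if $L_0 = L_*$). The resulting timetable $t$ is $(L_*,2)$-sparse, it increases by an amount in $[1,3]$ between consecutive vertices, and its values lie in $[0, 2T + 2L_0] \subseteq [0, 6T + 2L_*]$. The lemma follows with $\tau = \lfloor t \rfloor$ and $s = 2L_* + 6$.
\end{proof}

\section{Proof of Theorem \ref{thm:flow}} \label{sec:flow}

The schedule of Lemma \ref{lemma:schedule} sends several pebbles to the same vertex at once, whereas a vertex holds only one pebble. To make room, we contract connected sets of a large constant size before applying the lemma. The number of simultaneous visitors of such a set does not depend on its size, so they fit inside it. The pebbles they displace are restored afterwards by running the process backwards.

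\begin{lemma} \label{lemma:swap}
Let $\cP$ be a $T$-light family of paths in $G$, each with at least one edge, and suppose that no two paths share an endpoint. Let $\pi$ be the permutation which exchanges the two endpoints of each path and fixes all other vertices. Then $\rt(G,\pi) = O(T)$.
\end{lemma}
\begin{proof}
Let $s$ be given by Lemma \ref{lemma:schedule} and set $q = s + 2$. Choose a maximal collection of disjoint sets of exactly $q$ vertices, each inducing a connected subgraph, and call these sets \emph{depots}. By maximality, every component of the graph obtained by deleting the depots has fewer than $q$ vertices. We refer to the depots and these components as \emph{cells}. Let $H$ be the graph obtained from $G$ by contracting each cell to a vertex. Note that every edge of $H$ is incident to a depot.

The cells containing the endpoints of a given path contain at most $2q-2$ other endpoints. By greedy colouring, we can split $\cP$ into at most $2q$ subfamilies such that no cell contains endpoints of two paths from the same subfamily. We treat the subfamilies one after another, so we may assume that $\cP$ itself has this property. In each depot we can then choose $s$ vertices which are not endpoints. We call them \emph{slots}.

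\medskip\noindent\emph{The moves.}
For $P \in \cP$ with endpoints $a_P$ and $b_P$, choose a path $Q_0 Q_1 \ldots Q_r$ in $H$, with $a_P \in Q_0$ and $b_P \in Q_r$, which uses only cells met by $P$ (possibly $r = 0$). These paths form a $qT$-light family in $H$. Let $\tau(P,Q) \in [0, sqT]$ be the times given by Lemma \ref{lemma:schedule}.

For each depot $Q$, list the paths $P$ for which $\tau(P,Q)$ is defined in non-decreasing order of this value, and assign the $s$ slots of $Q$ to them cyclically. By \ref{s:load},
\begin{equation} \label{eq:slots}
    |\tau(P,Q) - \tau(P',Q)| \ge 7 \quad \text{if $P \neq P'$ are assigned the same slot of $Q$.}
\end{equation}

Fix $P$, and let $i_1 < \ldots < i_{k-1}$ be the indices $i$ with $0 < i < r$ for which $Q_i$ is a depot (so $k = 1$ if there are none). Set $i_0 = 0$ and $i_k = r$. As every edge of $H$ is incident to a depot, we have $i_j - i_{j-1} \le 2$ for all $j$. Let $x_0 = a_P$ and $x_k = b_P$, and for $0 < j < k$ let $x_j$ be the slot of $Q_{i_j}$ assigned to $P$. For $j = 1, \ldots, k$, the \emph{$j$-th move of $P$} takes place at time $\tau(P,Q_{i_j})$ and exchanges the pebbles which are then on $x_{j-1}$ and $x_j$.

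By \ref{s:speed}, the moves of $P$ take place in order, at distinct times, and the two moves involving a slot $x_j$ occur in the interval $[\tau(P,Q_{i_j}), \tau(P,Q_{i_j}) + 6]$. By \eqref{eq:slots}, no other path uses this slot during that interval. The vertices $a_P$ and $b_P$ are used only by moves of $P$. Consequently, the moves at any one time are disjoint transpositions. Moreover, when all moves are performed, the pebble $p_{a_P}$ travels along $x_0, x_1, \ldots, x_{k-1}$, and the last move of $P$ exchanges it with $p_{b_P}$.

\medskip\noindent\emph{Performing the moves.}
We show that any set of moves with the same time $z$ can be performed in $O(1)$ rounds. Say that the $j$-th move of $P$ \emph{occupies} the cells $Q_{i_{j-1}}, \ldots, Q_{i_j}$. There are at most three of them, so their union contains a path $y_0 y_1 \ldots y_\ell$ from $x_{j-1}$ to $x_j$ with $\ell < 3q$. Swapping successively along
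\[
    y_0y_1,\ y_1y_2,\ \ldots,\ y_{\ell-1}y_\ell,\ y_{\ell-2}y_{\ell-1},\ \ldots,\ y_0y_1
\]
performs the move in fewer than $6q$ rounds and returns every other pebble to where it was. If a move of $P$ at time $z$ occupies $Q$, then $z - 6 \le \tau(P,Q) \le z$. By \ref{s:load}, each cell is therefore occupied by at most $s$ moves at time $z$. We can thus greedily split these moves into $3s$ classes such that moves in the same class occupy disjoint sets of cells. Performing each class in parallel takes at most $18sq$ rounds in total.

\medskip\noindent\emph{Restoring the other pebbles.}
Consider two processes which start from the initial position. The first performs all moves in order of time. The second does the same, but omits the last move of each path. After any time $z$, the position in the first process is obtained from that in the second by interchanging $p_{a_P}$ and $p_{b_P}$ for every $P$ whose last move has time at most $z$. This follows by induction on $z$: a move common to both processes preserves the relation, and the last move of $P$ exchanges precisely these two pebbles in the first process.

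Now run the first process, and then run the moves of the second process in reverse order. The reversed moves take the final position of the second process to the initial position. Hence they take the final position of the first process to the initial position with $p_{a_P}$ and $p_{b_P}$ interchanged for every $P$. This achieves $\pi$ in at most $2 \cdot 18sq \cdot (sqT + 1) = O(T)$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
For the lower bound, identify $V(G)$ with $\mathbb Z_n$ and route each of the $n$ permutations $u \mapsto u + i$ in at most $\rt(G)$ rounds. Let $P_{uv}$ be a $u$--$v$ path contained in the trajectory of $p_u$ in the routing with $i = v - u$. It has at most $\rt(G) + 1$ vertices. In each of the $n$ routings, a given vertex is visited by at most $\rt(G) + 1$ pebbles. Thus every load is at most $\rt(G) + 1$.

For the upper bound, recall that every permutation is a product of two involutions, since a cyclic shift is a product of two reflections. It therefore suffices to route an involution $\pi$. Let $F = F(G)$ and let $(P_{uv})$ be a uniform flow witnessing this value. Following Valiant \cite{valiant}, for each transposition $(a\ b)$ of $\pi$ pick a uniformly random vertex $w$ and take an $a$--$b$ path inside $P_{aw} \cup P_{bw}$. These random paths have at most $2F$ vertices, and the expected number of them containing a vertex $x$ is at most $\frac1n \sum_{u,w} \Pr[x \in P_{uw}] \le F$. By Lemma \ref{lemma:rounding}, some choice of the paths is $5F$-light. Lemma \ref{lemma:swap} gives $\rt(G,\pi) = O(F)$.
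\end{proof}

\section{Proofs of Theorems \ref{thm:expansion} and \ref{thm:spectral}} \label{sec:expanders}

It remains to bound the flow number of an expander. For Theorem \ref{thm:expansion} we use duality and the region-growing argument of Leighton and Rao \cite{lr}, with an additional step which keeps all paths short when the degrees are unbounded.

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
For the lower bound, take a set $X$ attaining $\psi(G)$ and a permutation which maps $X$ into its complement. At most $|N(X)|$ pebbles leave $X$ in one round, so at least $1/\psi$ rounds are needed.

Let $V = V(G)$, $K = \log(\psi n)/\psi$ and $\eps = \psi/10$. Since $2/n \le \psi \le 2$, both $1$ and $1/\psi$ are $O(K)$. We shall use the following observation twice:
\begin{equation} \label{eq:growth}
    \text{if } 0 \le y_1,\ \ y_r \le 2n \ \text{ and } \ y_{j+1} \ge \max\{ y_j + 1, (1+\eps) y_j \} \text{ for } 1 \le j < r, \text{ then } r = O(K).
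\end{equation}
Indeed, such a sequence reaches $1/\eps$ within $\lceil 1/\eps \rceil$ steps, and after that it can continue for at most $\log(\psi n)/\log(1+\eps)$ steps.

By Theorem \ref{thm:flow}, it suffices to show that $F(G) = O(K)$. For a given $T$, the load vectors of uniform flows whose paths have at most $T$ vertices form a polytope. By the minimax theorem, it is thus enough to prove the following: for every $w \colon V \to \mathbb R_{\ge 0}$ with $w(V) = n$, there are $u$--$v$ paths $P_{uv}$, each with $O(K)$ vertices, such that
\begin{equation} \label{eq:dual}
    \sum_{u,v} w(P_{uv}) = O(Kn^2).
\end{equation}
Here the weight of a set or a path is the sum of the weights of its vertices. Fix such a function $w$.

\medskip\noindent\emph{Finding a core.}
Let $\ell(v) = \lfloor w(v) \rfloor + 1$, so that $\ell(V) \le 2n$. We first find a vertex $z$ and a set $B$ with $|B| > n/2$ such that every vertex of $B$ is joined to $z$ by a path of $\ell$-weight $O(K)$. Such a path has $O(K)$ vertices and $w$-weight $O(K)$.

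Start with $U = V$. While $U$ is non-empty, pick $z \in U$ and, for $v \in U$, let $\delta(v) \in \mathbb N \cup \{\infty\}$ be the least $\ell$-weight of a $z$--$v$ path in $G[U]$. For integers $r \ge 1$, define
\[
    I_r = \{ v \in U \colon \delta(v) < r \}, \qquad
    X_r = \{ v \in U \colon r \le \delta(v) < r + \ell(v) \}, \qquad
    y_r = \sum_{1 \le j < r} |X_j|.
\]
Then $N(I_r) \cap U \subseteq X_r$. Also, $I_r \cup X_r$ contains $X_j$ for all $j \le r$, and in particular it contains $z \in X_1$. A vertex $v$ belongs to at most $\ell(v)$ of the sets $X_j$, so $y_r \le \ell(I_r \cup X_r) \le 2n$. If $|X_j| > \eps y_j$, then $y_{j+1} \ge \max\{y_j + 1, (1+\eps)y_j\}$. By \eqref{eq:growth}, there is therefore some $r = O(K)$ with
\[
    |X_r| \le \eps y_r \le \eps\, \ell(I_r \cup X_r).
\]
Declare $I_r$ to be a \emph{piece}, discard $X_r$, and remove both sets from $U$.

When the process ends, there are no edges between distinct pieces, and at most $\eps \ell(V) \le \psi n/5 \le 2n/5$ vertices have been discarded. Suppose that all pieces have size at most $n/2$. Then some union $S$ of pieces satisfies $n/4 \le |S| \le n/2$: take a single piece of size at least $n/4$ if there is one, and otherwise add pieces one by one. All vertices of $N(S)$ were discarded, so $|N(S)| \le \psi n/5 < \psi |S|$, a contradiction. Hence some piece has more than $n/2$ vertices. We let $B$ be this piece, and $z$ the vertex from which it was grown.

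\medskip\noindent\emph{Reaching the core.}
A ball in $G$ which is disjoint from $B$ has fewer than $n/2$ vertices. Increasing its radius by one adds at least one vertex and multiplies its size by at least $1 + \psi$. By \eqref{eq:growth}, every vertex is within distance $D = O(K)$ of $B$.

For $k \ge D$, let $f_k(u)$ be the least $w$-weight of a path with at most $k$ edges from $u$ to $B$, not counting its last vertex. Thus $f_k$ vanishes on $B$, and $f_D \le n$. Let $g_k(u)$ be the minimum of $f_k$ over $u$ and its neighbours. Then $f_{k+1}(u) \le w(u) + g_k(u)$. For $y \ge 0$, the set $S = \{u \colon g_k(u) > y\}$ is disjoint from $B$, and $f_k > y$ on $S \cup N(S)$. Hence
\[
    (1+\psi) \, |\{u \colon g_k(u) > y\}| \le |\{u \colon f_k(u) > y\}|.
\]
Integrating over $y$ and writing $\Phi_k = \sum_u f_k(u)$, we obtain $\Phi_{k+1} \le n + \Phi_k/(1+\psi)$. For $j = \lceil \log(\psi n)/\log(1+\psi) \rceil = O(K)$, this gives
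\[
    \Phi_{D+j} \le \frac{n^2}{(1+\psi)^j} + \frac{(1+\psi)n}{\psi} \le \frac{4n}{\psi}.
\]
For each $u$, follow a path attaining $f_{D+j}(u)$ and continue from $B$ to $z$. This walk contains a $u$--$z$ path $W_u$ with $O(K)$ vertices, and $\sum_u w(W_u) \le 4n/\psi + O(Kn) = O(Kn)$. Choosing $P_{uv}$ inside $W_u \cup W_v$ gives \eqref{eq:dual}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:spectral}]
As $\lambda < d$, the graph $G$ is connected and $d \ge 2$. Trivially $F(G) \le n$, so $\rt(G) = O(n)$. It remains to prove the second bound in the definition of $R$. Let $\gamma = 1 - \lambda/d$, so that $m = \max\{d, 1/\gamma\}$.

Suppose first that $m = d$. Let $A$ be the adjacency matrix of $G$, let $M = A/d$, and set $k = \lceil \log(2n/d)/\log(d/\lambda) \rceil$. Each column of $M$ has Euclidean norm $d^{-1/2}$, so for all vertices $u$ and $v$ we have
\[
    \left| M^{k+2}(u,v) - \frac1n \right|
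    = \left| \left\langle M e_u, \left(M^k - \tfrac1n \mathbf 1 \mathbf 1^{\top}\right) M e_v \right\rangle \right|
    \le \frac{(\lambda/d)^k}{d} \le \frac{1}{2n}.
\]
Let $W_u$ be a simple random walk of length $k+2$ from $u$. Let $P_{uv}$ be a $u$--$v$ path contained in $W_u$, conditioned on the walk ending in $v$. This event has probability at least $1/(2n)$, so the load of a vertex $x$ is at most
\[
    2 \sum_{u,v} \Pr[W_u \text{ visits } x \text{ and ends in } v] \le 2 \sum_{i=0}^{k+2} \sum_u M^i(u,x) = 2(k+3).
\]
Thus $F(G) \le 2(k+3)$. As $\log(2n/d) \le 2\log(2 + n/d)$, Theorem \ref{thm:flow} gives the desired bound.

Suppose now that $m = 1/\gamma > d$. Then $\gamma < 1/2$, so $\log(d/\lambda) \le 2\gamma$. Every set $X$ with $|X| \le n/2$ sends at least $(d-\lambda)|X|/2$ edges to its complement \cite[Theorem 4.11]{hlw}, and hence $\psi(G) \ge \gamma/2$. The function $x \mapsto \log(2 + xn)/x$ is decreasing for $x > 0$, so Theorem \ref{thm:expansion} yields
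\[
    \rt(G) = O\left( \frac{\log(2 + \gamma n)}{\gamma} \right) = O\left( \frac{\log(2 + n/m)}{\log(d/\lambda)} \right). \qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:lower}} \label{sec:lower}

We use the following consequence of the eigenvalue bounds for random regular graphs due to Broder, Frieze, Suen, and Upfal \cite{bfsu}, Cook, Goldstein, and Johnson \cite{cgj}, and Tikhomirov and Youssef \cite{ty}. (The finitely many small values of $N$ are covered by increasing $\kappa$.)

\begin{lemma} \label{lemma:exist}
There is a constant $\kappa \ge 2$ such that an $(N, D, \kappa\sqrt D)$-graph exists whenever $N$ is even and $3 \le D \le N/2$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $\Delta = \lceil 4\kappa^2 \rceil \ge 16$. We prove the theorem with $C = \Delta$, which forces $n > d > \Delta^2$. Let $\gamma = 1 - \lambda/d$. Since a routing number is at least $1$, we may ignore the summand $1$ in the definition of $R$.

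\medskip\noindent\emph{Case 1: $\gamma \ge 1/(2\Delta)$.}
Set $D = \lceil (\kappa d/\lambda)^2 \rceil$, $b = \lceil d/D \rceil$ and $N = 4\lceil n/b \rceil$. Then $4 \le D \le d$ and $N \ge 2nD/d$, so there is an $(N,D,\kappa\sqrt D)$-graph $H$. Form $G$ by replacing each vertex of $H$ with $b$ independent vertices, and each edge with a complete bipartite graph. Then $G$ has $Nb = \Theta(n)$ vertices and degree $d' = Db = \Theta(d)$. Its non-zero eigenvalues are $b$ times those of $H$, and $b\kappa\sqrt D \le \lambda d'/d$. We have $N \ge 2 + n/m$ and, as $d/\lambda$ is bounded away from $1$, also $\log(D+1) = O(\log(d/\lambda))$. Therefore
\[
    \rt(G) \ge \diam(H) \ge \frac{\log N}{\log(D+1)} = \Omega\left( \frac{\log(2 + n/m)}{\log(d/\lambda)} \right).
\]

\medskip\noindent\emph{Case 2: $\gamma < 1/(2\Delta)$.}
We may assume that $\gamma \ge 1/n$, because the graph constructed for $\gamma = 1/n$ has routing number $\Omega(n)$ and serves for all smaller $\gamma$ as well. Thus $m \le n$. Set
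\[
    M = 2\lceil m \rceil, \qquad N = 2\Delta \lceil n/m \rceil, \qquad k = \lceil \gamma M \rceil, \qquad \theta = \Delta k/M.
\]
Since $\gamma M \ge 2$, we have $k \le 2\gamma M$, and so $16\gamma \le \theta \le 1$. By Lemma \ref{lemma:exist}, there exist an $(M,d,d/2)$-graph $J$ and an $(N,\Delta,\Delta/2)$-graph $H$.

Let $G_0$ be a disjoint union of copies of $J$, with vertex sets $V_x$ for $x \in V(H)$. For each edge $xy$ of $H$, choose $k$ vertices in $V_x$ and $k$ vertices in $V_y$ and pair them up, using no vertex twice. This is possible as $\Delta k \le M$. Let $\sigma$ be the involution which exchanges the two vertices in each pair. Let $A_0$ and $A_1$ be the adjacency matrices of $G_0$ and of its image under $\sigma$, and let $G$ be the graph on $V(G_0) \times \{0,1\}$ with adjacency matrix
\[
    \begin{pmatrix} A_0 & A_1 \\ A_1 & A_0 \end{pmatrix}.
\]
This is a simple $2d$-regular graph with $2MN = \Theta(n)$ vertices.

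We check that $G$ is a $(2MN, 2d, 2\lambda)$-graph. Its eigenvalues are those of $A_0 + A_1$ together with those of $A_0 - A_1$. The eigenvalues of $A_0$ and $A_1$ lie in $[-d/2, d]$. Hence those of $A_0 - A_1$ have absolute value at most $3d/2 \le 2\lambda$, and those of $A_0 + A_1$ are at least $-d$. It remains to bound the second largest eigenvalue of $A_0 + A_1$. Let $\Pi_0$ and $\Pi_1$ be the orthogonal projections onto the spans of the vectors $\mathbf 1_{V_x}$ and of the vectors $\mathbf 1_{\sigma(V_x)}$, respectively. In the positive semidefinite order we have $A_i \preceq \frac d2 (I + \Pi_i)$, and so
\[
    A_0 + A_1 \preceq d I + \tfrac d2 (\Pi_0 + \Pi_1).
\]
The non-zero eigenvalues of $\Pi_0 + \Pi_1$ coincide with those of the Gram matrix of the $2N$ unit vectors $\mathbf 1_{V_x}/\sqrt M$ and $\mathbf 1_{\sigma(V_x)}/\sqrt M$. Writing $A_H$ for the adjacency matrix of $H$, this Gram matrix is
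\[
    \begin{pmatrix} I & Y \\ Y & I \end{pmatrix}, \qquad \text{where } Y = (1-\theta) I + \frac{\theta}{\Delta} A_H.
\]
Apart from a simple eigenvalue $1$, all eigenvalues of $Y$ have absolute value at most $1 - \theta/2$. The second largest eigenvalue of $\Pi_0 + \Pi_1$ is thus at most $2 - \theta/2$, and that of $A_0 + A_1$ is at most $2d - \theta d/4 \le 2d(1-\gamma) = 2\lambda$, as required.

Finally, we bound $\rt(G)$. Say that a vertex $(u,i)$ of $G$ \emph{lies over} $x$ if $u \in V_x$, and call it a \emph{port} if $\sigma(u) \neq u$. There are $2\Delta kN$ ports. The ends of an edge of $G$ lie over vertices at distance at most $2$ in $H$, and they lie over the same vertex unless one of them is a port. Consider the sum, over all pebbles, of the distance in $H$ between the vertices over which the pebble and its destination lie. A matching has at most $2\Delta kN$ edges containing a port, so one round decreases this sum by at most $8\Delta kN$. As $\Delta$ is a constant, the average distance in $H$ is $\Omega(\log N)$. For a uniformly random permutation, the expected initial value of the sum is therefore $\Omega(MN\log N)$. Using $k \le 2\gamma M$, $N \ge 2 + n/m$ and $\gamma \le \log(d/\lambda)$, we conclude that
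\[
    \rt(G) = \Omega\left( \frac{M \log N}{k} \right) = \Omega\left( \frac{\log N}{\gamma} \right) = \Omega\left( \frac{\log(2 + n/m)}{\log(d/\lambda)} \right). \qedhere
\]
\end{proof}

Taking $d$ to be a large constant, we obtain for every $\gamma \in [1/n, 1/2]$ a graph of bounded degree with $\Theta(n)$ vertices, vertex expansion at least $\gamma/2$ and routing number $\Omega(\log(2 + \gamma n)/\gamma)$. Thus the upper bound in Theorem \ref{thm:expansion} is also optimal over its whole range. The lower bound there is attained, up to a constant factor, by stars and paths.

\section{Concluding remarks} \label{sec:remarks}

The reduction to involutions, and the idea of bringing two pebbles together, exchanging them and undoing the preparatory steps, go back to Alon, Chung, and Graham \cite{acg} and are also used by Nenadov \cite{nenadov}. McManamon and Yu \cite{my} use a similar reversal in a model of pebble motion with vacancies. Nenadov builds paths whose corresponding edges already form matchings, by means of nonblocking networks, and this is where strong expansion enters his proof. Lemma \ref{lemma:swap} works with any light family of paths, and so expansion is only needed to supply a flow.

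Whether $F(G) \le T$ can be decided by a linear program of polynomial size, with one unit flow for each pair $(u,v)$ in a network made of $T$ layers of copies of $V(G)$. By Theorem \ref{thm:flow}, the routing number of an arbitrary graph can thus be approximated within a constant factor in polynomial time.

Lemma \ref{lemma:swap} also determines the order of $\rt(G,\pi)$ for each non-trivial involution $\pi$. It is the least $T$ for which the transposed pairs can be joined by a $T$-light family of paths, because the trajectories in a routing with $r$ rounds contain an $(r+1)$-light family. This fails for other permutations. If $\pi$ rotates the cycle $C_n$ by one step, then the edges form a $2$-light family joining each $v$ to $\pi(v)$. However, in any routing the signed displacements of the pebbles sum to $0$ and are all congruent to $1$ modulo $n$, so some pebble makes at least $n-1$ steps. We leave open the following question: can $\rt(G,\pi)$ be approximated within a constant factor in polynomial time, for every connected graph $G$ and every permutation $\pi$?

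\end{document}
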